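# The positive mass theorem fails for higher-order GJMS operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge3$ we construct a closed manifold of positive scalar curvature on which the GJMS operator $P_{2k}$ is positive and has a positive Green function, but the mass is negative. For $k=3$ we do so in dimensions 7, 8 and 9, with all the curvatures $Q_{2j}$, operators $P_{2j}$ and Green functions positive for $j=1,2,3$. For every $k\ge 2$ we also give locally conformally flat examples of dimension $2k+1$ whose mass is negative at every point.

## 1. Introduction

Let $(M^n,g)$ be closed, with $n>2k$ and $\Delta=\nabla^*\nabla$. Let $P_{2k}=\Delta^k+\cdots$ be the GJMS operator and $Q_{2k}=\frac2{n-2k}P_{2k}1$. Thus $Q_2$ is a positive multiple of the scalar curvature. If $P_{2k}$ is invertible and $n\le 2k+3$, its Green function satisfies
$$G_{2k}(x,y)=\gamma\big(|y|^{2k-n}+m(x)+o(1)\big)$$
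in conformal normal coordinates at $x$ [LP, MV]. Here $\gamma|y|^{2k-n}$ is the Euclidean fundamental solution. The number $m(x)$ is the *mass*. In odd dimensions $\gamma m(x)$ is the local zeta value studied by Ludewig [L]. When $n=2k+1$, it is given by $m(x)=\lim_{y\to x}(\gamma^{-1}G_{2k}(x,y)-1/d(x,y))$. The sign of $m(x)$ is conformally invariant, as are the conditions $P_{2k}>0$ and $G_{2k}>0$.

### Previous results

- For $k=1$ and $P_2>0$, the mass is positive except on the conformal sphere. This is the positive mass theorem of Schoen–Yau and Witten; see [BW] for all dimensions.
- For $k=2$, the same holds if $P_2>0$ and $G_4>0$. This is due to Humbert–Raulot [HR], Gursky–Malchiodi [GM], Hang–Yang [HY] and Avalos–Laurain–Lira [ALL].
- For $k\ge3$, positivity is known in special cases. These include quotients of spheres [L], Kleinian manifolds with Poincaré exponent below $(n-2k)/2$ (the setting of [QR]), and perturbations of the round metric [GKW2].

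Ludewig [L] asked whether there is a positive mass theorem for $k\ge3$. Positive mass is assumed, together with $G_{2k}>0$, in the existence theorem of Mazumdar–Vétois [MV]. It is also assumed in the compactness theorems of Mazumdar–Premoselli [MP] and Gong–Kim–Wei [GKW1, GKW2]. The paper [GKW2], of November 2026, records that it remains an assumption for all $k\ge 3$. Gong–Li–Wei [GLW] showed that $Q_2,Q_4,Q_6>0$ does not imply $G_6>0$. That leaves open the sign of the mass when the Green function is positive.

### New results

**Theorem A.** Let $n\in\{7,8,9\}$. There is a smooth metric on $S^2\times S^{n-2}$ such that
$$Q_{2j}>0,\qquad P_{2j}>0,\qquad G_{2j}>0\qquad (j=1,2,3),$$
and the mass of $P_6$ is negative at some point.

**Theorem B.** Let $k\ge2$ and $n=2k+1$. There is a closed, connected, locally conformally flat $n$-manifold on which $P_{2k}>0$ and $G_{2k}>0$, and the mass of $P_{2k}$ is negative at every point. Moreover $P_{2j}>0$ for $1\le j\le k-3$. In particular, for $k\ge4$ the metric can be chosen with positive scalar curvature.

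So the positive mass theorem for orders two and four is false at every higher order. The mass hypothesis in the theorems quoted above does not follow from their other hypotheses. The case $k=2$ of Theorem B also shows that $P_2>0$ cannot be dropped at order four. We do not decide whether, for $k\ge4$, positivity of *all* the lower-order operators forces positive mass.

The two proofs are independent. Theorem A (§§2–4) uses the instability of the Ricci-flat cone over $S^2\times S^2$ [HHS]. At a Ricci-flat metric, the second variation of $\int Q_6$ in transverse-traceless directions is a negative multiple of the cube of the Lichnerowicz Laplacian (compare [Ma, GKW2]). An unstable perturbation therefore adds a positive potential to $P_6$ while hardly changing $P_2$ and $P_4$. Theorem B (§§5–6) transfers the negative mass of $\mathbb H^4\times\mathbb{RP}^{2k-3}$ to compact quotients by a spectral gap. Many small necks then make the Green function positive.

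## 2. A singular model

In §§2–4, $n\in\{7,8,9\}$ and $\alpha=(n-6)/2$. Let $N=S^2\times S^2$ with metric $g_1+g_2$, each factor having curvature 3. Then $|S^4|/|N|=3/2$, and the cone $\mathcal C$ over $N$ is Ricci-flat. Let $Y$ be the unit sphere of $\mathcal C\times\mathbb R^{n-4}$, with metric
$$g_Y=dr^2+\sin^2r\,(g_1+g_2)+\cos^2r\,g_{S^{n-5}},\qquad 0\le r\le\pi/2 .$$
Off $\Sigma=\{r=0\}=S^{n-5}$ it is smooth, with $\mathrm{Ric}=(n-1)g_Y$. The set $\{r=\pi/2\}$ is a totally geodesic copy of $N$. For $x=(r,\omega,z)$ put $s=\sin r$ and $\xi=z\cos r$. Primes refer to a second point $y$.

For any metric define
$$L_j=\prod_{i=1}^j(\Delta+c_i),\qquad c_i=\left(\tfrac n2+i-1\right)\left(\tfrac n2-i\right)>0\qquad(j\le3).$$
Where $\mathrm{Ric}=(n-1)g$ one has $P_{2j}=L_j$ [Go]. Let $K$ be the kernel of $L_3^{-1}$ on $Y$, defined using the Friedrichs Laplacian.

### 2.1. A lower bound for $K$

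By separation of variables [Ch], the heat kernel of the cone over a $b$-dimensional link $Z$ is given by
$$(4\pi t)^{\frac{b+1}2}p_t=e^{-\frac{s^2+s'^2}{4t}}f_Z\!\left(\tfrac{ss'}{2t};\omega,\omega'\right),\qquad f_Z(u)=(2\pi)^{\frac{b+1}2}u^{\frac{1-b}2}I_\nu(u).$$
Here $s,s'$ are the radii, $\nu=(\Delta_Z+(b-1)^2/4)^{1/2}$, and operators are identified with their kernels. The Mellin transform of $e^{-u}I_\nu(u)$ gives
$$R_Z:=\frac{2^{-\alpha}}{\Gamma(\alpha)}\int_0^\infty e^{-u}f_Z(u)u^{\alpha-1}du=c(b,\alpha)\frac{\Gamma(\nu+\alpha-\frac{b-1}2)}{\Gamma(\nu-\alpha+\frac{b+1}2)}.\tag{1}$$
For a round sphere, $f_Z=e^{u\omega\cdot\omega'}$ and $R_Z=|\omega-\omega'|^{-2\alpha}$. For $b=n$ the quotient of Gamma functions is $L_3^{-1}$. Hence $K=\gamma R_Y$. The cone over $Y$ is $\mathcal C\times\mathbb R^{n-4}$, so
$$K(x,y)=\frac{\gamma2^{-\alpha}}{\Gamma(\alpha)}\int_0^\infty e^{-u(1-\xi\cdot\xi')}f_N(uss';\omega,\omega')\,u^{\alpha-1}du.\tag{2}$$
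In particular $K=\gamma R_N$ on $N\times N$.

**Lemma 1.** Let $H=\frac32\gamma\,(2-2\xi\cdot\xi'+2ss')^{-\alpha}$. Then $K\ge H$, with equality if $x$ or $y$ lies on $\Sigma$.

*Proof.* The cone $\mathcal C$ is the blow-down of a complete Ricci-flat manifold (see §3). By convergence of heat kernels [D], it satisfies the Li–Yau inequality $|\nabla\log p_t|^2-\partial_t\log p_t\le 5/(2t)$ [LY]. Insert the formula for $p_t$ and keep only the radial part of the gradient. This gives $|\partial_u\log f_N|\le1$. Since $f_N(0)=|S^4|/|N|=3/2$, we get $f_N(u)\ge\frac32e^{-u}$. Now use (2). ∎

### 2.2. Adding a potential on $\Sigma$

**Lemma 2.** The kernel $K$ is positive definite on $L^2(\Sigma)$. Let $V>0$ and $x\in Y$. Suppose $u$ is continuous off $x$, is $O(d(x,\cdot)^{6-n})$, and satisfies
$$u(y)+V\int_\Sigma u(\sigma)K(\sigma,y)\,d\sigma=K(x,y).\tag{3}$$
Then $u$ is the function $G_V(x,\cdot)$ in (4) below, which is strictly positive.

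*Proof.* Put
$$\tau=\frac{\cos r\cos r'}{(1+s)(1+s')},\qquad \zeta=z\cdot z',\qquad h=\tfrac32\gamma\,((1+s)(1+s'))^{-\alpha}.$$
Then $H=h(1-2\tau\zeta+\tau^2)^{-\alpha}=\sum_lh_l$, where $h_l=h\tau^lC_l^\alpha(\zeta)$. The Gegenbauer polynomials $C^\alpha_l$ are the zonal harmonics of $\Sigma$. Therefore, with $\beta=\frac32\gamma\alpha|\Sigma|$,
$$\int_\Sigma h_l(x,\sigma)h_{l'}(\sigma,y)\,d\sigma=\delta_{ll'}\frac{\beta}{l+\alpha}h_l(x,y).$$
So $K$ has eigenvalues $\beta/(l+\alpha)>0$ on $\Sigma$. The restriction $u|_\Sigma$ is integrable, and (3) determines its spherical harmonic expansion. Substituting this back into (3) gives
$$G_V=K-\sum_l\frac{V\beta}{l+\alpha+V\beta}h_l=(K-H)+h\int_0^1\frac{\alpha\,v^{\alpha+V\beta-1}(1-v^2\tau^2)}{(1-2v\tau\zeta+v^2\tau^2)^{\alpha+1}}\,dv.\tag{4}$$
On $\Sigma\times\Sigma$ the series are read as distributions. The last expression is positive by Lemma 1. ∎

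For $x,y\in N$ we have $\tau=0$. Thus
$$\gamma^{-1}G_V=R_N-\tfrac32\,4^{-\alpha}\frac{V\beta}{\alpha+V\beta}\qquad\text{on }N\times N.\tag{5}$$

### 2.3. The mass of the model

**Lemma 3.** The limit $m_N=\lim_{d\to0}\big(R_N-(2\sin\frac d2)^{-2\alpha}\big)$, where $d$ is distance in $N$, exists. It satisfies $m_N<\frac32\,4^{-\alpha}$.

*Proof.* For $b=4$ the quotient in (1) is $F(\Delta_Z)$. For $\alpha=\frac12,1,\frac32$ respectively,
$$F(\lambda)=(\lambda+\tfrac94)^{-1/2}(\lambda+\tfrac54)^{-1},\qquad(\lambda+2)^{-1},\qquad(\lambda+\tfrac94)^{-1/2}.$$
Each is completely monotone, so $F(\lambda)/F(0)=\int e^{-\lambda t}d\mu(t)$ for a probability measure $\mu$. Hence $R_Z=a_\alpha|S^4|\int p^Z_t\,d\mu$ for $Z=N$ and $Z=S^4$, where $p_t^Z$ is the heat kernel of $Z$. The constant is the mean of $|\omega-\omega'|^{-2\alpha}$ over $S^4$, namely
$$a_\alpha=\frac{6\cdot4^{-\alpha}}{(2-\alpha)(3-\alpha)}.$$

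Both spaces are symmetric with $\mathrm{Ric}=3g$. By the short-time expansion, their heat kernels at distance $d$ differ by $O\big(1+t^{-2}e^{-d^2/4t}(d^4+td^2)\big)$, which is bounded. Dominated convergence gives
$$m_N=a_\alpha\int D\,d\mu,\qquad D(t)=\tfrac32\operatorname{Tr}e^{-t\Delta_N}-\operatorname{Tr}e^{-t\Delta_{S^4}}.$$
We claim that
$$D(t)\le\tfrac2{45}+\tfrac12(1-e^{-2t}).\tag{6}$$
This gives $\int D\,d\mu\le\frac{49}{90}-\frac{F(2)}{2F(0)}$, which is less than $0.55$, $0.30$, $0.181$ in the three cases. The lemma requires $\int D\,d\mu<(2-\alpha)(3-\alpha)/4$, and these thresholds are $\frac{15}{16},\frac12,\frac3{16}$. So it remains to prove (6).

*Case $t\ge0.26$.* Put $y=e^{-2t}<0.6$. The heat trace of each factor of $N$ is at most $1+3y^3+5.1y^9$. That of $S^4$ is at least $1+5y^2+14y^5+30y^9$. Therefore
$$D\le\tfrac12-5y^2+9y^3-14y^5+13.5y^6\le\tfrac12-y\,(5y-9y^2+5.9y^4).$$
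On $[\frac13,0.6]$ the last bracket is decreasing and exceeds $\frac12$. For $y\le\frac13$ we get $D\le\frac12-2y^2\le\frac12(1-y)+\frac1{32}$. Both give (6).

*Case $t\le0.26$.* Let $\theta(t)=\sum_{l\ge0}(2l+1)e^{-t(l+1/2)^2}$. The two traces are $e^{3t/2}\theta(3t)^2$ and $\frac16e^{9t/4}(-\theta'(t)-\theta(t)/4)$. The Euler–Maclaurin formula reads
$$\Big|\sum_{l\ge0}\phi(l+\tfrac12)-\int_0^\infty\phi-\frac{\phi'(0)}{24}+\frac{7\phi'''(0)}{5760}-\frac{31\phi^{(5)}(0)}{967680}\Big|\le\frac{\|\phi^{(6)}\|_{L^1(0,\infty)}}{30240}.$$
Apply it to $2xe^{-tx^2}$ and $2x^3e^{-tx^2}$. In Hermite polynomials, $2x=H_1$ and $2x^3=(H_3+6H_1)/4$. By Cauchy–Schwarz and orthogonality, the two $L^1$ norms are at most $712t^2$ and $3204t$. Hence, for all $t>0$,
$$\theta(t)\le\frac1t+\frac1{12}+\frac{7t}{480}+\frac{t^2}{36},\qquad-\theta'(t)\ge\frac1{t^2}-\frac7{480}-0.114\,t .$$
For $t\le0.26$ it follows that
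$$6t^2e^{-3t/2}D\le\Big(1+\frac t4+\frac{21t^2}{160}+\frac{3t^3}4\Big)^2-\Big(1+\frac{3t}4+\frac{9t^2}{32}\Big)\Big(1-\frac t4-\frac{17t^2}{480}-\frac{t^3}8\Big)\le\frac{4t^2}{15}+2t^3 .$$
In this range $e^{3t/2}\le\min(1+2t,\frac32)$. So $D\le\frac2{45}+0.6t\le\frac2{45}+t-t^2$, which implies (6). ∎

## 3. Smooth metrics that produce the potential

Böhm [Bö] constructed a complete Ricci-flat metric $dr^2+a(r)^2g_1+b(r)^2g_2$ on $\mathbb R^3\times S^2$ that is asymptotic to $\mathcal C$. That is, $a/r-1$ and $b/r-1$ tend to zero at infinity, together with all their $r\partial_r$-derivatives.

Fix $\Lambda>0$ and a smooth cutoff $0\le\chi\le1$, equal to 1 on $(-\infty,\frac12]$ and to 0 on $[1,\infty)$. For small $\kappa>0$ put
$$\delta=\sqrt{\Lambda\kappa},\qquad\eta=e^{-1/\kappa^2},\qquad\psi(r)=\delta\,r^{(1+\kappa)/2}\chi(r)\big(1-\chi(r/2\eta)\big).$$
For $\varepsilon\ll\eta$ let $a_*=r+\chi(r/\eta)(\varepsilon a(r/\varepsilon)-r)$, and define $b_*$ in the same way. Then
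$$g_\kappa=dr^2+\frac{\sin^2r}{r^2}\big(e^{2\psi}a_*^2g_1+e^{-2\psi}b_*^2g_2\big)+\cos^2r\,g_{S^{n-5}}$$
is a smooth metric on $M=S^2\times S^{n-2}$. It equals $g_Y$ for $r\ge1$. As $\kappa\to0$ it converges to $Y$, smoothly on $\{r>0\}$ and globally in the measured Gromov–Hausdorff sense. Convergence of points and functions below refers to this identification. Constants may depend on $\Lambda$ but not on $\kappa$.

Let $\rho=(\sin^2r+\varepsilon^2)^{1/2}$. The balls $B(x,c\rho(x))$, rescaled to unit size, have uniformly bounded geometry. On $\{r\le1\}$, the metric is uniformly bi-Lipschitz to the product $g_\times$ of the rescaled Böhm metric with $S^{n-5}$, which has $\mathrm{Ric}\ge0$. So there is a uniform Poincaré inequality, and all balls of radius $R\le\operatorname{diam}M$ satisfy
$$|B_R|\asymp R^n,\qquad\int_{B_R}\rho^{-e}\le C_eR^{n-e}\quad(0\le e<5).\tag{7}$$

Let $A$ be the Schouten tensor, $J=\operatorname{tr}A$, and $B$ the Bach tensor. We use two consequences of the explicit formulas for $P_2,P_4,P_6$ (see [CH, (1-1), (1-2)]). First, their lower-order coefficients are polynomials in $A$, $B$ and their covariant derivatives. Second,
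$$Q_6=\Delta^2J-4\Delta|A|^2+\frac{16}{n-4}\langle A,B\rangle+\cdots.\tag{8}$$
Each omitted term is either cubic in $A$, or quadratic with a factor $J$ or a derivative of $J$.

**Lemma 4.** Put $E=A-\frac12g_\kappa$ and $W_j=P_{2j}1-L_j1$. If $\varepsilon=\varepsilon(\kappa)$ is small enough, the following hold for $j=1,2,3$.

(a) $|E|\le C\delta\rho^{-3/2}$, and $P_{2j}-L_j=W_j+\sum_{i=1}^{2j-2}\Phi_i\nabla^i$ with $|\Phi_i|\le C\delta\rho^{1/2+i-2j}$.

(b) $|W_j|\le C\delta^2(\rho^{3/2-2j}+\rho^{1+\kappa-2j}1_{r\ge\eta})$, and $W_3\ge-C\delta^2(\rho^{-9/2}+\eta^{-5}1_{r\le2\eta})$.

(c) $\int_{B_R}|W_3|\le CR^{n-5}$, and $W_3\,dv\to V\,d\sigma_\Sigma$ weakly as $\kappa\to0$. Here $V=c(n)\Lambda$ with $c(n)>0$.

*Proof.* Fix $\kappa$. On $\{r\le\eta/2\}$ we have $|\nabla^i(g_\kappa-g_\times)|\le C\rho^{2-i}$, and $g_\times$ has bounded parallel Ricci tensor. Hence $|\nabla^iE|\le C\rho^{-i}$ there. Also $E\to0$ smoothly on compact subsets of $\{0<r\le\eta\}$ as $\varepsilon\to0$. So we can choose $\varepsilon$ such that
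$$|\nabla^iE|\le\delta^2\rho^{-1/2-i}\qquad(r\le\eta,\ i\le4).$$
For $r\ge\eta$, the definition of $\psi$ gives $|\nabla^iE|\le C\delta\rho^{-3/2-i}$.

Schematically $B=\nabla^2E+\mathrm{Weyl}*E$, and the formula for $P_{2j}$ reduces to $L_j$ when $E=0$. So every term of $P_{2j}-L_j$ contains a factor $\nabla^iE$. By scaling, this proves (a), and also (b) on $\{r\le\eta\}$.

For $\eta\le r\le1$, the quantity $r^{2j}W_j$ is a smooth function of $r\in[0,1]$ and of the $(r\partial_r)^i\psi$. It vanishes when $\psi=0$. It is even in $\psi$, as one sees by exchanging the two spheres. This gives the first bound in (b). It also gives
$$W_3=\delta^2r^{\kappa-5}\big(q(\kappa)+O(r)\big)\qquad(2\eta\le r\le\tfrac12),\tag{9}$$
where $q$ is a polynomial that can be computed with $Y$ replaced by $\mathcal C\times\mathbb R^{n-5}$.

We now show $q(0)>0$. Let $\mathsf t=r^2(g_1-g_2)$. On the cone, every $\phi(r)\mathsf t$ is transverse-traceless, and the Lichnerowicz Laplacian acts by
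$$\Delta_L(\phi\,\mathsf t)=\big(-\phi''-4\phi'/r-6\phi/r^2\big)\mathsf t .$$
Take $\psi=\delta r^{1/2}$, so the first variation of the metric is $2\psi\mathsf t$. Then $J=O(\delta^2)$, and up to $O(\delta^2)$,
$$A=\frac{\Delta_L(\psi\mathsf t)}{n-2}=-\frac{31\,\delta}{4(n-2)}r^{-3/2}\mathsf t,\qquad B=-\Delta_LA=\frac{15}{4r^2}A .$$
By homogeneity, the $\delta^2$ terms of $J$ and $|A|^2$ are multiples of $r^{-1}$ and $r^{-3}$. On the five-dimensional cone, $\Delta^2r^{-1}=\Delta r^{-3}=0$. So only $\langle A,B\rangle=\frac{15}{4r^2}|A|^2$ contributes to (8) at order $\delta^2$, and $q(0)>0$.

The second bound in (b) now follows from (9). Finally, $\delta^2\int_{2\eta}^Rr^{\kappa-1}dr=\Lambda(R^\kappa-(2\eta)^\kappa)\to\Lambda$ for each fixed $R>0$. With (b), (7) and (9), this gives (c) with $V=q(0)|N|\Lambda$. ∎

## 4. Proof of Theorem A

By Lemma 3, we can fix $\Lambda$ so large that
$$m_V:=m_N-\tfrac32\,4^{-\alpha}\frac{V\beta}{\alpha+V\beta}<0 .$$

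### Step 1. The reference kernels

Let $K_j$ be the kernel of $L_j^{-1}$ on $(M,g_\kappa)$, and write $d=d(z,y)$. We claim that
$$K_j(z,y)\asymp d^{2j-n},\qquad|\nabla_z^iK_j(z,y)|\le Cd^{2j-n-1}\min(d,\rho(z))^{1-i}\quad(1\le i\le4),\tag{10}$$
and that $K_3\to K$ uniformly away from the diagonal.

By (7) and the Poincaré inequality, the heat kernel $p_t$ has uniform two-sided Gaussian bounds and Hölder estimates for $t\le1$ [SC]. We have $K_j=\int_0^\infty\omega_j(t)p_t\,dt$, where $\omega_j>0$, $\omega_j\asymp t^{j-1}$ near 0, and $\omega_j$ decays exponentially. This gives the first estimate. The same argument applies to any product of $j$ of the factors $\Delta+c_i$.

By Lemma 4(a) and (7), $\sup_x\int_0^1e^{-t\Delta}(\mathrm{Ric}_-)(x)\,dt\le C\delta$. Bochner's formula, the Feynman–Kac formula and Khasminskii's lemma then give
$$|\nabla e^{-t\Delta}f|^2\le2e^{-t\Delta}|\nabla f|^2\qquad(t\le1).$$
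The standard semigroup interpolation of Bakry and Ledoux yields
$$e^{-t\Delta}f^2\ge2\int_0^te^{-s\Delta}|\nabla e^{-(t-s)\Delta}f|^2ds\ge t\,|\nabla e^{-t\Delta}f|^2 .$$
Taking $f=p_t(\cdot,y)$ gives $|\nabla p_{2t}|^2\le Ct^{-1-n/2}p_{2t}$. This proves (10) for $i=1$. For $i>1$, apply interior estimates to $K_j(\cdot,y)-K_j(z,y)$ on $B(z,c\min(d,\rho))$.

Any subsequential limit of the heat kernels yields bounded solutions of the heat equation on $Y\setminus\Sigma$, with prescribed compactly supported initial data. Such solutions are unique, because $e^{Ct}/\sin r$ is a supersolution that blows up at $\Sigma$. So the limit is the Friedrichs heat kernel, and $K_3\to K$.

### Step 2. Positivity of the operators

Put $S(z,y)=(P_{2j}-L_j)_zK_j(z,y)$ and $Tu(y)=\int u(z)S(z,y)\,dz$. Then $L_j^{-1}P_{2j}=I+T$. Lemma 4 and (10) give
$$|S(z,y)-W_j(z)K_j(z,y)|\le C\delta\big(\rho(z)^{3/2-2j}d^{2j-1-n}+\rho(z)^{-3/2}d^{2-n}\big).$$
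Thus $|S|$ is bounded by a sum of terms $w(z)d^{-b}$, with $b\ge n-2j$ and $\int_{B_R}w\le CR^{b+1/2}$. The constant is $O(\delta)$ for every term except $W_3K_3$. For such a term and $0\le e\le n-2j$,
$$\int d(x,z)^{-e}\,w(z)\,d(z,y)^{-b}\,dz\le C\,d(x,y)^{-\max(e-1/4,\,0)}.\tag{11}$$
Indeed, with $\ell=d(x,y)$, the balls of radius $\ell/2$ about $x$ and $y$ each contribute $O(\ell^{1/2-e})$. The remaining dyadic shells of radius $R\ge\ell/2$ contribute $O(R^{1/2-e})$ each.

We claim that for small $\kappa$,
$$\|u\|_\infty\le C\|(I+sT)u\|_\infty\qquad(0\le s\le1).\tag{12}$$
For $j\le2$ this holds because $\|T\|=O(\delta)$. For $j=3$ we have $T=T_0+O(\delta)$, where $T_0u=L_3^{-1}(W_3u)$. By Lemma 4(c), the ball $B(y,R)$ contributes $O(R)\|u\|_\infty$ to $T_0u(y)$. With (10), this shows that $T_0$ maps bounded families to equicontinuous families.

If (12) failed, a subsequence of normalized counterexamples would therefore converge uniformly to some $u\in C(Y)$ with
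$$\|u\|_\infty=1,\qquad u+sV\int_\Sigma u(\sigma)K(\sigma,\cdot)\,d\sigma=0 .$$
Since $K$ is positive definite on $\Sigma$, we get $u|_\Sigma=0$ and then $u=0$. This contradiction proves (12).

By (12), the self-adjoint elliptic operators $L_j+s(P_{2j}-L_j)$ are injective for $0\le s\le1$. Since $L_j>0$, continuity of the lowest eigenvalue gives $P_{2j}>0$.

### Step 3. Positivity of the Green functions

The function $G=G_{2j}(x,\cdot)$ satisfies $(I+T)G=K_j(x,\cdot)$. With $i_0=4n$, put
$$U=G-\sum_{i<i_0}(-T)^iK_j(x,\cdot)=(-T)^{i_0}G .$$
By (11), $U$ is bounded for each $\kappa$. Also by (11), $(I+T)U=(-T)^{i_0}K_j(x,\cdot)$ is bounded uniformly in $\kappa$. Now (11) and (12) give
$$|G_{2j}-K_j|\le Cd^{2j-n+1/4}.\tag{13}$$
For $j\le2$ the constant is $O(\delta)$, so $G_2>0$ and $G_4>0$. For $j=3$ we get $G_6>0$ when $d\le d_0$, with $d_0$ independent of $\kappa$.

Let $x_\kappa\to x\in Y$. Away from $x_\kappa$, the functions $G=K_3-TG$ are equicontinuous up to an error $O(\delta)$. Moreover $\int_{B(x_\kappa,R)}|GW_3|\le CR$. By Lemma 4(c), every subsequential limit solves (3), so it equals $G_V(x,\cdot)$. Hence $G_6\to G_V$ uniformly on $\{d\ge d_0\}$. By Lemma 2, $G_6>0$ for small $\kappa$.

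### Step 4. The mass

Take $x\in N$. Near $x$ the metric is $g_Y$. Since it is Einstein, $\cos^{-4}(d/2)\,g_Y$ has determinant $1+O(d^4)$ in its own normal coordinates, where $d=d(x,\cdot)$. So it differs from a conformal normal metric by a factor $1+O(d^4)$. This does not affect the constant term, because $n-6<4$. Its distance function from $x$ is $2\tan(d/2)$. Conformal covariance gives
$$m(x)=\lim_{y\to x}\big(\gamma^{-1}G_6(x,y)-(2\sin\tfrac d2)^{6-n}\big).$$
The difference $G_6(x,\cdot)-G_V(x,\cdot)$ solves $L_3u=0$ on a fixed ball about $x$. It tends to zero on an annulus, and hence also at $x$. Letting $y\to x$ along $N$ and using (5), we obtain $m(x)\to m_V<0$ as $\kappa\to0$.

### Step 5. Making all three curvatures positive

It remains to choose a conformal factor. For a large constant $\Theta$, let
$$f=\Theta\delta^2\big(\rho^{-19/4}+\eta^{-5}\chi(r/4\eta)\big),\qquad v=L_3^{-1}f>0,\qquad u=1+v .$$
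Then $f\le C\Theta\delta^2\rho^{-5}$ and $\int_{B_R}f\le C\Theta\delta^2R^{n-5}$. By (10), $v\le C\Theta\delta^2$ and $|\nabla v|\le C\Theta\delta^2(1+|\log\rho|)$. Interior estimates then give
$$|\nabla^iv|\le C\Theta\delta^2\rho^{3/4-i}\qquad(1\le i\le4).$$

The curvature $Q_{2j}$ of $u^{4/(n-6)}g_\kappa$ has the sign of $P_{2j}(u^p)$, where $p=\frac{n-2j}{n-6}$. Note that $p=1$ for $j=3$. For small $\delta$, Lemma 4(a) and the bounds on $v$ give
$$P_{2j}(u^p)\ge pu^{p-1}L_jv+u^pW_j-C(\Theta)\,\delta^3\rho^{5/4-2j}.$$
We have $L_3v=f$. For $j=1,2$, the kernel of $L_jL_3^{-1}$ is at least $cd^{6-2j-n}$. Integrating over a ball of radius $C\rho$ gives
$$L_jv\ge c\,\Theta\delta^2\big(\rho^{5/4-2j}+\rho^{1-2j}1_{r\ge\eta}\big).$$
Compare these with Lemma 4(b). Choosing first $\Theta$ large and then $\kappa$ small makes $P_{2j}(u^p)>0$ for $j=1,2,3$. The properties in Steps 2–4 are conformally invariant, so Theorem A follows. ∎

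## 5. Negative mass from a spectral gap

From now on $k\ge2$ and $n=2k+1$, and the notation of §§2–4 is dropped. We divide Green functions of $P=P_{2k}$ by $\gamma$, so that $G=1/d+m+o(1)$.

**Proposition 5.** There are closed, connected, locally conformally flat $n$-manifolds $M_0$ with the following properties.

1. $P>0$, and $P_{2j}>0$ for $1\le j\le k-3$.
2. $G>-\frac1{20}$, and the mass satisfies $-0.7<m_0<-\frac12$ everywhere.
3. The mean of $G(x,\cdot)$ is a constant $b>0$, which can be taken arbitrarily small.

*Proof.* **The operator.** On $\mathbb H^4\times S^{2k-3}$, consider the product of a $\lambda$-eigenfunction of $\Delta_{\mathbb H^4}$ with a spherical harmonic of degree $l$. The operator $P_{2j}$ acts on it by the scalar
$$\prod_{i=0}^{j-1}\Big(\lambda-\tfrac94+(l+k-1-j+2i)^2\Big).\tag{14}$$
This is a case of the factorization in [CM]. It also follows by writing the metric as $|y|^{-2}(dx^2+dy^2)$ on $\mathbb R^3\times(\mathbb R^{2k-2}\setminus0)$, and applying the Euclidean $\Delta^j$ to functions homogeneous in $y$.

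**The model.** Let $X=\mathbb H^4\times\mathbb{RP}^{2k-3}$, and let $t,\theta$ be the distances in the two factors. Put
$$G_X=\sum_\pm(2\cosh t\pm2\cos\theta)^{-1/2}-\frac{3\pi}8\varphi(t),\qquad\varphi(t)=\frac2\pi\int_{-1}^1\frac{\sqrt{1-x^2}\,dx}{(\cosh t-x\sinh t)^{1/2}} .$$
The sum is the conformal transform of the Euclidean kernel, plus its antipodal image. The function $\varphi$ is the spherical function with $\lambda=5/4$, so $P\varphi=0$ by (14). Thus $G_X$ is a fundamental solution, with mass
$$\tfrac12-\tfrac{3\pi}8=-0.678\ldots$$

Let $I(\tau)=\int_{-1}^1(1-\tau x)^{-1/2}\sqrt{1-x^2}\,dx$. Then
$$\tfrac{3\pi}8\varphi=2(2\cosh t)^{-1/2}\,I(\tanh t)/I(1).$$
The function $I$ is even and convex, and $I'(\tau)=O(|\log(1-\tau)|)$ as $\tau\to1$. By convexity, the sum in $G_X$ is at least $2(2\cosh t)^{-1/2}$, and it exceeds this by $O(e^{-5t/2})$. Therefore
$$G_X\ge0,\qquad G_X=O(te^{-5t/2})\quad(t\to\infty).\tag{15}$$
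By elliptic estimates, the derivatives of $G_X$ decay at the same rate.

**The lattices.** Consider the spin group of $x_1^2+\dots+x_4^2-\sqrt2x_5^2$ over $\mathbb Q(\sqrt2)$. Its congruence subgroups $\Gamma'$ act cocompactly on $\mathbb H^4$. We use the known uniform spectral gap
$$\lambda_1(\mathbb H^4/\Gamma')\ge\tfrac{25}{32}\left(3-\tfrac{25}{32}\right)>\tfrac54 .\tag{16}$$
It follows from the Burger–Sarnak restriction theorem [BS] for $\mathrm{Spin}(3,1)\subset\mathrm{Spin}(4,1)$, the Jacquet–Langlands correspondence, and the bound $7/64$ towards the Ramanujan conjecture [BB]. The stronger bound $\lambda_1\ge2$ is in [BC].

Put $e=2k-2$, and fix a large prime $\ell\equiv1\pmod{8e}$. Let $F$ be the group of maps $x\mapsto ax+c$ of $\mathbb F_\ell$ with $a^e=1$. It acts irreducibly on the span of the characters $\exp(2\pi iax/\ell)$ with $a^e=1$. Since $e$ is even, this span is closed under conjugation. So we have an absolutely irreducible representation $F\to O(e)$. By Schur's lemma it fixes no nonzero spherical harmonic of degree 2.

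Embed $F\subset GL_2(\mathbb F_\ell)\subset Sp_4(\mathbb F_\ell)\cong\mathrm{Spin}_5(\mathbb F_\ell)$. The prime $\ell$ splits in $\mathbb Q(\sqrt2)$. By strong approximation, the principal congruence subgroup of level $3^h$ maps onto $\mathrm{Spin}_5(\mathbb F_\ell)$. Let $\Gamma$ be the preimage of $F$, and $\Gamma'$ the kernel. For large $h$ the group $\Gamma$ is torsion-free, and the injectivity radius of $\mathbb H^4/\Gamma$ tends to infinity with $h$. Set $M_0=X/\Gamma$, where $\Gamma$ acts on the second factor through $F$.

**The spectrum.** Functions on $M_0$ lift to $(\mathbb H^4/\Gamma')\times S^{2k-3}$, and only even $l$ occur. Consider (14) with $j=k$.

- If $\lambda>0$, every factor is at least $\lambda-\frac54$, which is uniformly positive by (16).
- If $\lambda=0$ and $l=0$, exactly two factors are negative.
- The case $\lambda=0$, $l=2$ does not occur, by the choice of $F$.
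- If $\lambda=0$ and $l\ge4$, every factor is at least $27/4$.

Hence $P\ge c>0$ uniformly in $h$. For $j\le k-3$ every factor in (14) is positive. This proves property 1. Property 3 holds because $P1$ is a fixed positive constant and the volume tends to infinity.

**The Green function.** Cut off $G_X$ in the region $R-1\le t\le R$, where $R$ is below the injectivity radius of $\mathbb H^4/\Gamma$. Transplant it to $M_0$. The cutoff region has volume $O(e^{3R})$. By (15), the error in the equation is $O(Re^{-R})$ in both $L^2$ and $L^\infty$. Since $P\ge c$, local elliptic estimates show that $G$ differs from the transplanted kernel by a smooth function of size $O(Re^{-R})$. Letting $h,R\to\infty$ gives property 2. ∎

## 6. Proof of Theorem B

We join two copies of $M_0$ by many small necks. Their combined effect is to add a prescribed constant to the Green function.

Fix $M_0$ with $b<\frac1{10}$. Define $\vartheta\in(0,1)$ and $c_1,c_2$ by
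$$c_2=\frac{\vartheta b}{1-\vartheta^2}=\frac15,\qquad c_1=\vartheta c_2 .$$
Then $\vartheta>\frac12$ and $c_1>\frac1{10}$. Let $Z=M_0\sqcup M_0$, with $G=0$ between the two copies. Constants may now depend on $M_0$.

For small $r$, choose $N\asymp r^{-n}$ pairs of points $(p,p^*)$, with one point in each copy. We require the points to be $10r$-separated, and the pairs to equidistribute in $M_0\times M_0$ as $r\to0$. To arrange this, partition $M_0$ into cells of equal volume and put equally many pairs in each product of two cells. Refine the partition slowly as $r\to0$. Write $p^{**}=p$. Separation implies
$$N^{-1}\sum_p(r+d(x,p))^{-a}\le C_a\qquad(0\le a<n).\tag{17}$$

Choose uniformly controlled conformal charts centred at the points, each isometric at its centre. In these charts, functions are transformed by the conformal law for $P$. Thus $P=\Delta^k$ there, and $G(x,y)-|x-y|^{-1}$ is uniformly smooth. Balls about the points refer to these charts.

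Let $\varepsilon=\vartheta/(bN)$. Remove the balls $B_\varepsilon(p)$, and glue chart $p$ to chart $p^*$ by $x\mapsto x^*=\varepsilon^2x/|x|^2$. This gives a closed, connected, locally conformally flat manifold $Z_\varepsilon$. Functions are matched by the Kelvin transform $v^\sharp(x)=\frac\varepsilon{|x|}v(x^*)$, which preserves the equation $\Delta^kv=0$.

### Step 1. The matching operator

Let $\mathcal H$ be the Banach space of families $v=(v_p)$ of bounded solutions of $\Delta^kv_p=0$ on $B_r(p)$, with the supremum norm. Put $\|v\|_2^2=N^{-1}\sum_p\|v_p\|_\infty^2$.

In chart $p$, the function $v_{p^*}^\sharp$ is defined for $|x|>\sigma:=\varepsilon^2/r$. Cut it off between radii $2\sigma$ and $3\sigma$, and apply $\Delta^k$. This gives
$$v_{p^*}^\sharp(x)=\int|x-z|^{-1}d\mu_p(z)\qquad(|x|\ge3\sigma).$$
The measure $\mu_p$ is supported in $B_{3\sigma}(p)$. It has total mass $\varepsilon v_{p^*}(0)$ and total variation $O(\varepsilon\|v_{p^*}\|_\infty)$.

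Let $E_pv=\int G(\cdot,z)\,d\mu_p(z)$. Then $E_pv-v_{p^*}^\sharp$ extends to a solution on $B_{3r}(p)$, of size $O(\varepsilon\|v_{p^*}\|_\infty)$. Define $T:\mathcal H\to\mathcal H$ by
$$(Tv)_p=\sum_qE_qv-v_{p^*}^\sharp .$$
Put
$$w_v(x)=\varepsilon\sum_{d(x,q)>3r}G(x,q)\,v_{q^*}(0).$$
We have $|G|\le C/d$ and $|\nabla G|\le C/d^2$. Cauchy–Schwarz and (17) with $a=2,4$ give
$$|w_v|\le C\|v\|_2,\qquad|w_v(x)-w_v(x')|\le C(d(x,x')+r)\|v\|_2 .$$
In the same way, $(Tv)_p=w_v+O(r)\|v\|_2$ on $B_{2r}(p)$, and $\sum_qE_qv=w_v+O(r)\|v\|_2$ outside these balls.

Suppose $v_p(0)=\phi(p)+o(1)$ uniformly as $r\to0$, with $\phi\in C(Z)$. By equidistribution, $w_v\to\vartheta\Pi\phi$, where $\Pi\phi$ is the mean of $\phi$ over the opposite copy. It follows that for small $r$,
$$\|v\|_\infty\le C\|(I-sT)v\|_\infty\qquad(0\le s\le1).$$
Indeed, normalized counterexamples would subconverge to a nonzero $\phi\in C(Z)$ with $\phi=s\vartheta\Pi\phi$. This is impossible since $\vartheta<1$. By the method of continuity, $I-T$ is invertible with a uniform bound.

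### Step 2. The Green function of $Z_\varepsilon$

Represent points of $Z_\varepsilon$ in $Z\setminus\bigcup B_\varepsilon(p)$. If $y\in B_{2r}(p)$, use the flat chart at $y$ and set $\lambda_y=\varepsilon/|y|\le1$. Otherwise set $\lambda_y=0$ and omit all terms involving $y^*$. Let $G^\circ(x,y)=G(x,y)-|x-y|^{-1}$ if $x,y$ lie in the same ball $B_{2r}(p)$, and $G^\circ=G$ otherwise.

Fix $y$, and define $a\in\mathcal H$ by $a_q=G^\circ(\cdot,y)+\lambda_yG^\circ(\cdot,y^*)$. Solve $v=a+Tv$, and put
$$u=G(\cdot,y)+\lambda_yG(\cdot,y^*)+\sum_qE_qv .$$
Near each sphere $\partial B_\varepsilon(q)$, the function $u$ equals $v_q+v_{q^*}^\sharp$, plus possibly a pole term. The pole term is $|x-y|^{-1}$ in the ball containing $y$, and $\lambda_y|x-y^*|^{-1}$ in the ball containing $y^*$. These two terms are Kelvin transforms of each other. So $u$ descends to a fundamental solution on $Z_\varepsilon$ with pole $y$. Since $y$ is arbitrary, $P$ is injective on $Z_\varepsilon$, and $u$ is its Green function $G_\varepsilon(\cdot,y)$.

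By (17), $\|a\|_2\le C$. So $v-a=(I-T)^{-1}Ta$ is uniformly bounded. Take any sequence $r\to0$ along which $y$, $y^*$ and $\lambda_y$ converge. By Step 1, $Tv$ subconverges to some $\phi\in C(Z)$.

The products $G(x,q)a_{q^*}(0)$ in the sum defining $w_a$ have bounded mean square, by (17) with exponent 4. So equidistribution applies to them. It gives $w_a\to\vartheta b\lambda_y$ on the copy containing $y$, and $w_a\to\vartheta b$ on the other copy. The equation $\phi=\lim w_a+\vartheta\Pi\phi$ then gives $\phi=c_1+\lambda_yc_2$ on the first copy and $\phi=c_2+\lambda_yc_1$ on the second.

Define $\widetilde G=G^\circ+c_1$ for two points in the same copy, and $\widetilde G=c_2$ for points in different copies. We have shown that, uniformly in $x$ and $y$,
$$G_\varepsilon(x,y)=\text{pole term}+\widetilde G(x,y)+\lambda_x\widetilde G(x^*,y)+\lambda_y\widetilde G(x,y^*)+\lambda_x\lambda_y\widetilde G(x^*,y^*)+o(1).\tag{18}$$

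### Step 3. Signs

There are three cases in (18).

- *No pole term occurs.* Then every $\widetilde G$ is at least $\frac1{10}-\frac1{20}-o(1)$.
- *$x$ and $y$ lie in the same ball.* Then the pole term is at least $1/(4r)$, and the other terms are bounded.
- *$x$ and $y^*$ lie in the same ball.* Then $\widetilde G(x,y)=\widetilde G(x^*,y^*)=c_2$, and the other two terms are $O(\lambda_x+\lambda_y)$. The pole term is at least $\lambda_y/(2|x|)\ge\max(\lambda_x,\lambda_y)/(4r)$.

In each case $G_\varepsilon>0$ for small $r$. Letting $x\to y$ in (18) gives the mass:
$$m(y)=m_0(y)+\lambda_y^2m_0(y^*)+(1+\lambda_y^2)c_1+2\lambda_yc_2+o(1).$$
Therefore
$$m(y)\le(1+\lambda_y^2)\left(2c_2-\tfrac12\right)+o(1)\le-\tfrac1{10}+o(1)$$
uniformly in $y$. So the mass is negative everywhere.

### Step 4. Positivity of the operators

Fix a small $r$, and let $j=k$ or $1\le j\le k-3$. We first show that $P_{2j}$ is injective on $Z_{\varepsilon'}$ for every $0<\varepsilon'\le\varepsilon$.

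For $j=k$, decreasing $\varepsilon$ only decreases $\vartheta$, so Step 1 holds uniformly. The construction in Step 2 then gives a fundamental solution for every pole. For $j\le k-3$, use the same construction with Kelvin weight $(\varepsilon'/|x|)^{n-2j}$. The measures $\mu_p$ now have total variation $O(\varepsilon^{n-2j}\|v\|_\infty)$. By (17), $\|T\|=O(N\varepsilon^{n-2j})<1$, so again the construction applies.

By continuity of the lowest eigenvalue, it is enough to prove $P_{2j}>0$ for very small $\varepsilon'$. On the punctured manifold $Z$, choose a conformal metric $g'$ equal to $|x|^{-2}|dx|^2$ near each puncture. Since $P_{2j}>0$ on $M_0$ and $2j<n$, the Hardy–Rellich inequalities give
$$\int uP_{2j}u\,dv_{g'}\ge c\|u\|^2_{H^j(g')}$$
for compactly supported $u$.

The metric $g'$ descends to $Z_{\varepsilon'}$. Its necks are cylinders of length $L\to\infty$ as $\varepsilon'\to0$. Choose $\chi_1^2+\chi_2^2=1$, with $\chi_i$ supported in the $i$th copy together with the necks, and with derivatives $O(1/L)$. Then
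$$\int uP_{2j}u=\sum_i\int\chi_iu\,P_{2j}(\chi_iu)+O(1/L)\|u\|_{H^j}^2\ge c'\|u\|_{H^j}^2$$
for large $L$. This proves Theorem B. ∎

**Remark (rigidity also fails).** Formula (18), and the positivity of $P$ and $G_\varepsilon$, hold uniformly for $c_2\in[\frac15,2]$. At a point outside the balls, the mass is $m_0+c_1+o(1)$. This changes sign as $c_2$ runs over the interval. So for some $\varepsilon$ the mass vanishes at that point, although $Z_\varepsilon$ has infinite fundamental group.

## References

- [ALL] R. Avalos, P. Laurain, J. Lira, *A positive energy theorem for fourth-order gravity*, Calc. Var. PDE 61 (2022).
- [BB] V. Blomer, F. Brumley, *On the Ramanujan conjecture over number fields*, Ann. of Math. 174 (2011).
- [BC] N. Bergeron, L. Clozel, *Quelques conséquences des travaux d'Arthur pour la topologie des variétés hyperboliques*, Invent. Math. 192 (2013).
- [Bö] C. Böhm, *Non-compact cohomogeneity one Einstein manifolds*, Bull. Soc. Math. France 127 (1999).
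- [BS] M. Burger, P. Sarnak, *Ramanujan duals II*, Invent. Math. 106 (1991).
- [BW] S. Brendle, Y. Wang, *A dimension descent scheme for the positive mass theorem in arbitrary dimension*, arXiv:2604.08473.
- [Ch] J. Cheeger, *Spectral geometry of singular Riemannian spaces*, J. Differential Geom. 18 (1983).
- [CH] X. Chen, F. Hou, *Remarks on GJMS operator of order six*, Pacific J. Math. 289 (2017).
- [CM] J. Case, A. Malchiodi, *A factorization of the GJMS operators of special Einstein products and applications*, J. London Math. Soc. 110 (2024).
- [D] Y. Ding, *Heat kernels and Green's functions on limit spaces*, Comm. Anal. Geom. 10 (2002).
- [GKW1] L. Gong, S. Kim, J. Wei, *Compactness and non-compactness theorems of the fourth- and sixth-order constant Q-curvature problems*, arXiv:2502.14237.
- [GKW2] L. Gong, S. Kim, J. Wei, *An ambient metric framework for sharp compactness of the constant $Q_{2N}$-curvature problem*, arXiv:2611.06551.
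- [GLW] L. Gong, M. Li, J. Wei, *A counterexample to a strong maximum principle for the sixth-order GJMS operator*, arXiv:2608.24148.
- [GM] M. Gursky, A. Malchiodi, *A strong maximum principle for the Paneitz operator and a non-local flow for the Q-curvature*, J. Eur. Math. Soc. 17 (2015).
- [Go] A. R. Gover, *Laplacian operators and Q-curvature on conformally Einstein manifolds*, Math. Ann. 336 (2006).
- [HHS] S. Hall, R. Haslhofer, M. Siepmann, *The stability inequality for Ricci-flat cones*, arXiv:1111.4981.
- [HR] E. Humbert, S. Raulot, *Positive mass theorem for the Paneitz–Branson operator*, Calc. Var. PDE 36 (2009).
- [HY] F. Hang, P. Yang, *Sign of Green's function of Paneitz operators and the Q curvature*, IMRN (2015).
- [L] M. Ludewig, *Asymptotic expansions and conformal covariance of the mass of conformal differential operators*, arXiv (2016).
- [LP] J. Lee, T. Parker, *The Yamabe problem*, Bull. Amer. Math. Soc. 17 (1987).
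- [LY] P. Li, S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).
- [Ma] Y. Matsumoto, *A GJMS construction for 2-tensors and the second variation of the total Q-curvature*, Pacific J. Math. 262 (2013).
- [MP] S. Mazumdar, B. Premoselli, *Compactness of conformal metrics with constant Q-curvature of higher order*, arXiv:2510.00888.
- [MV] S. Mazumdar, J. Vétois, *Existence results for the higher-order Q-curvature equation*, Calc. Var. PDE 63 (2024).
- [QR] J. Qing, D. Raske, *On positive solutions to semilinear conformally invariant equations on locally conformally flat manifolds*, IMRN (2006).
- [SC] L. Saloff-Coste, *Aspects of Sobolev-type inequalities*, Cambridge Univ. Press, 2002.
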